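\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathcal H}}

\title[Cylindrical one-phase singularities]{Uniqueness and generic regularity for cylindrical one-phase singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the one-phase Bernoulli problem near singularities modeled on cylinders over the strictly minimizing cones with bi-orthogonal symmetry, which include the De~Silva--Jerison cone. We prove that such a blow-up is unique, for a spine of any dimension, and that these singular points lie on $C^{1,\alpha}$ submanifolds. We then show that they do not occur for generic boundary data in dimensions up to $10$. This is one dimension more than the decay of positive Jacobi fields can give.
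\end{abstract}

\maketitle

\section{Introduction}

We prove the uniqueness of blow-ups at a family of non-isolated singularities of the one-phase free boundary problem, and we show that generic minimizers avoid these singularities in dimensions up to $10$. Throughout, a \emph{minimizer} is a non-negative local minimizer, in an open subset of $\bR^d$, of the Alt--Caffarelli functional \cite{AC}
\[
\cJ(u,B):=\int_B |\nabla u|^2+\chi_{\{u>0\}}.
\]
At a free boundary point $X$, the rescalings $\rho^{-1}u(X+\rho\,\cdot)$ converge along subsequences to one-homogeneous minimizers, called \emph{blow-ups} \cite{W}. Blow-ups are flat for $d\le 6$, by work of Caffarelli--Jerison--Kenig, Jerison--Savin and OpenAI \cite{CJK,JS,OAI}. De~Silva--Jerison \cite{DJ} found a singular one in $\bR^7$.

A basic question is whether the blow-up depends on the subsequence. Engelstein--Spolaor--Velichkov \cite{EnSV} proved that it does not when one blow-up has an isolated singularity; see also \cite{ERZ,CV}. From dimension $8$ on, a blow-up can be a cylinder, singular along a linear subspace called its \emph{spine}. The singular set is rectifiable by Edelen--Engelstein \cite{EE}. To our knowledge, however, uniqueness at a given point was not known for any singular cylinder; compare the survey \cite{F}.

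We answer this question for cylinders over the $O(n-k)\times O(k)$-invariant cones
\[
U_{n,k}(x)=c_{n,k}\,|x|\;{}_2F_1\Bigl(\frac{n-1}{2},-\frac12;\frac k2;\frac{|x''|^2}{|x|^2}\Bigr)_+,\qquad x=(x',x'')\in\bR^{n-k}\times\bR^k,
\]
where $1\le k\le n-2$. Firester--Tsiamis--Wang proved that these cones are strictly stable for $n\ge7$ \cite{FTW1}. They also proved that they are strictly minimizing, with the possible exception of twenty pairs with $7\le n\le19$ and $k\ge n-4$ \cite[Theorem 1.4]{FTW2}. In particular, our results apply to $U_{7,2}$ and to the De~Silva--Jerison cone $U_{7,1}$.

\begin{theorem}\label{thm:unique}
Let $n\ge7$, suppose that $U_{n,k}$ is strictly minimizing, and let $C(x,z):=U_{n,k}(x)$ on $\bR^d=\bR^n\times\bR^\ell$, for any $\ell\ge0$. There is $\alpha>0$ with the following property. Given a minimizer $u$, let $\Sigma(u)$ be the set of points at which some blow-up is a rotation of $C$. Then $u$ has a unique blow-up $C_X$ at every $X\in\Sigma(u)$, and
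\[
\sup_{B_\rho}|u(X+\cdot)-C_X|=O(\rho^{1+\alpha})\qquad\text{as }\rho\to0.
\]
Near each of its points, $\Sigma(u)$ is a closed subset of an $\ell$-dimensional $C^{1,\alpha}$ submanifold.
\end{theorem}

The corresponding problem for minimal hypersurfaces goes back to Simon \cite{S1,S2}. For the Simons cone, the first Jacobi field has the integer degree $-2$. This creates Jacobi fields of degree one on the cylinder that are not rotations, and the case $\ell=1$ already requires the delicate analysis of Sz\'ekelyhidi \cite{Sz}; see also \cite{FTW3}. We show that this resonance never occurs for the cones $U_{n,k}$, which is why every $\ell$ can be treated. Let $\lambda_1$ be the first eigenvalue of the linearized problem on the link, and let $\gamma=\gamma_+(n,k)$ be the larger root of $\gamma(\gamma+n-2)=\lambda_1$.

\begin{proposition}\label{prop:spectrum}
For every $n\ge7$ and $1\le k\le n-2$, we have $\gamma\in(-2,-1)$. The only other eigenvalues not exceeding $n-1$ are $0$ and $n-1$, and their eigenspaces are generated by translations and rotations, respectively.
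\end{proposition}

The bound $\gamma>-2$ is the main estimate of \cite{FTW1}, where $\gamma<-1$ was observed numerically. For $k=1$, the description of the low eigenspaces appears in \cite{EnSV,ERZ}.

\subsection{Generic regularity}

We call a family of minimizers $(u_t)_{t\in(0,1)}$ in a fixed open set \emph{increasing} if, for some $c>0$,
\begin{equation}\label{eq:increasing}
u_t\ge\bigl(1+c(t-s)\bigr)u_s\qquad\text{for all }s<t.
\end{equation}
This covers the setting of Fern\'andez-Real--Yu \cite{FY1,FY2}. There, the boundary data $g_t$ are non-decreasing and $g_t\ge g_s+(t-s)$ on $\{g_s>0\}$, and the minimizers are ordered. For bounded continuous data, the maximum principle in $\{u_s>0\}$ then gives \eqref{eq:increasing}.

\begin{theorem}\label{thm:generic}
Let $C$ be as in Theorem~\ref{thm:unique} and let $(u_t)$ be an increasing family of minimizers. For almost every $t$,
\[
\Sigma(u_t)=\varnothing\quad\text{if }\ell\le3,\qquad\qquad \dimH\Sigma(u_t)\le\ell-2+\gamma<\ell-3\quad\text{if }\ell\ge4.
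\]
In particular, if $d\le10$, then for almost every $t$ no blow-up of $u_t$ is a cylinder over a strictly minimizing cone $U_{n,k}$.
\end{theorem}

Generic minimizers are known to be smooth for $d\le8$, by \cite{FY2} and \cite{OAI}. The argument of \cite{FY2} separates singular points in time according to the decay of positive Jacobi fields. Even with the exact rate of each cone, this mechanism gives only the bound $\ell-1+\gamma$, which is positive for $\ell=3$. Thus the sharp eigenvalue bound conjectured in \cite[Conjecture 1.3]{FTW1} would reach $d=9$ and stop there. For the cones $U_{n,k}$, Theorem~\ref{thm:generic} gains a full further dimension. We do not prove that conjecture, and we do not exclude other singularity models in dimensions $9$ and $10$.

\subsection{Method and related work}

The main tool is a compactness statement, Proposition~\ref{prop:compact}, which prevents the difference of two minimizers from concentrating at the spine. Non-concentration estimates were introduced by Simon \cite{S1}. The use of minimizing leaves to obtain them is due to Sz\'ekelyhidi \cite{Sz}; see also \cite{ESz}. We replace the construction of barriers by a blow-up argument.

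This argument also allows us to compare a minimizer with its own slice $u(x,0)$ rather than with a cone. The distance to the cone may decay slowly, because of Jacobi fields that do not depend on $z$. The oscillation along the spine does not see those fields, and we show that it controls the separation of singular points in time. The last step is a dichotomy between faster decay and a smaller singular set, in the spirit of Figalli--Ros-Oton--Serra \cite{FRS} and Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW}.

\section{Preliminaries}

We write $U=U_{n,k}$, $X=(x,z)\in\bR^n\times\bR^\ell$, $r=|x|$ and $\omega=x/r$. The spine is $S=\{r=0\}$, and $\Omega=\{C>0\}$. The letters $c,K$ denote positive constants that may change from line to line.

\subsection{Minimizers}
We use the following facts; see \cite{AC,W,V}.
\begin{enumerate}[(M1)]
\item A minimizer in $B_2$ with a zero in $B_1$ is Lipschitz in $B_{3/2}$, with a dimensional constant. If $X\in\overline{\{u>0\}}$, then $\sup_{B_s(X)}u\ge cs$.
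\item Locally bounded sequences of minimizers subconverge to minimizers, locally uniformly and in energy. The convergence is smooth near regular free boundary points of the limit.
\item At a free boundary point $X$, the Weiss energy
\[
W(u,X,\rho)=\rho^{-d}\cJ(u,B_\rho(X))-\rho^{-d-1}\int_{\partial B_\rho(X)}u^2
\]
is non-decreasing in $\rho$, and is constant only for cones. Its limit at $\rho=0$, the \emph{density}, is upper semicontinuous. We write $\Theta$ for the density of $C$ at the origin.
\item If $u\le w$ are minimizers that agree at a point of $\overline{\{u>0\}}$, then they agree on a component of $\{u>0\}$. This is the strong maximum principle of \cite{EdSV}, combined with the Hopf lemma.
\end{enumerate}

\subsection{Jacobi fields and leaves}

A \emph{Jacobi field} on $C$ is a function $v$, smooth on $\overline\Omega\setminus S$, such that
\[
\Delta v=0\quad\text{in }\Omega,\qquad \partial_\nu v+Hv=0\quad\text{on }\partial\Omega\setminus S.
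\]
Here $\nu$ is the inner normal and $H=-C_{\nu\nu}$. Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of the associated Robin problem on the link $\{U>0\}\cap\mathbb S^{n-1}$, which is connected. Let $\psi_m$ be orthonormal eigenfunctions, with $\psi_1>0$. By \cite[Proposition 1.4]{FTW1}, $\lambda_1>8-2n$. Hence the two roots $\gamma_m$ and $2-n-\gamma_m$ of $\sigma(\sigma+n-2)=\lambda_m$ satisfy
\begin{equation}\label{eq:roots}
2-n-\gamma_m<4-n<-2<\gamma=\gamma_1\le\gamma_m .
\end{equation}

When $U$ is minimizing, there are global minimizers $\underline U\le U\le\overline U$ with smooth free boundaries. Their dilates $\underline U_\tau=\tau\underline U(\cdot/\tau)$ and $\overline U_\tau=\tau\overline U(\cdot/\tau)$ foliate the two sides of the graph of $U$ and converge to $U$ as $\tau\to0$ \cite{DJS,EdSV}. By \cite{DJS}, each leaf approaches $U$ at one of the rates $r^{\gamma}$ or $r^{2-n-\gamma}$. The cone is \emph{strictly minimizing} if both approach it at the slow rate, so that
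\begin{equation}\label{eq:leaves}
\overline U-U\ge c(1+r)^\gamma\ \text{ on }\{U>0\},\qquad U-\underline U\ge c(1+r)^\gamma\ \text{ on }\{\underline U>0\}.
\end{equation}

The following linearization is standard; compare \cite{DJS,EdSV,FY2}.

\begin{lemma}\label{lem:linearize}
Let $u_i,w_i$ be minimizers converging to $C$ locally uniformly in an open set $O\subset\bR^d\setminus S$. Suppose that $(w_i-u_i)/\delta_i$ is locally bounded. Then a subsequence converges locally smoothly in $O\cap\Omega$ to a Jacobi field $v$. Setting $v=0$ outside $\overline\Omega$, we have
\begin{equation}\label{eq:limsup}
\limsup_{i\to\infty}\ \delta_i^{-1}|w_i-u_i|(X_i)\le|v(X)|\qquad\text{whenever }X_i\to X\in O.
\end{equation}
The boundedness assumption holds if $w_i\ge u_i$, the set $O\cap\Omega$ is connected, and $\delta_i=(w_i-u_i)(X_*)>0$ for a fixed $X_*\in O\cap\Omega$.
\end{lemma}

\begin{proof}
Inside $\Omega$ the difference is harmonic, and outside $\overline\Omega$ it eventually vanishes by (M1). Near a point of $\partial\Omega$, take partial hodograph transforms in the direction of the normal at that point. By (M2) these converge smoothly. They solve the same quasilinear elliptic equation, with the same oblique boundary condition, on a fixed half-ball. Their difference therefore solves a linear oblique problem with smoothly converging coefficients. Its supremum is comparable to that of $|w_i-u_i|$, with ratio tending to $1$ on small neighborhoods since $|\nabla C|=1$ on $\partial\Omega\setminus S$. It has a sign if $w_i-u_i$ does. The claims follow from the Schauder estimates and the Harnack inequality.
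\end{proof}

\subsection{Two covering lemmas}
We take the following from \cite[Proposition 7.3 and Corollary 7.8]{FRS}.

\begin{lemma}\label{lem:flat}
Let $A\subset\bR^d$. Suppose that for every $X\in A$, every $\ve>0$ and all sufficiently small $\rho$, the set $A\cap B_\rho(X)$ lies within $\ve\rho$ of some $j$-plane through $X$. Then $\dimH A\le j$.
\end{lemma}

\begin{lemma}\label{lem:sard}
Let $A\subset\bR^d\times(0,1)$ have a projection to $\bR^d$ of dimension at most $j$, and let $s>0$. Suppose that for every $(X,t)\in A$ and $\ve>0$, all $(X',t')\in A$ with $X'$ sufficiently close to $X$ satisfy $t'-t\le|X'-X|^{s-\ve}$. Then for almost every $t$, the slice $\{X:(X,t)\in A\}$ is empty if $j<s$, and has dimension at most $j-s$ if $j\ge s$.
\end{lemma}

\section{Analysis of the linearized problem}

\subsection{The spectrum of the link}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
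Let $j=n-k$, and write $|x''|=r\sin\theta$ and $U=rf(\theta)$ for $0\le\theta\le\theta_0$. Put
\[
\varpi=\cos^{j-1}\theta\,\sin^{k-1}\theta,\qquad \kappa=-\varpi'/\varpi=(j-1)\tan\theta-(k-1)\cot\theta .
\]
Then $f''-\kappa f'+(n-1)f=0$. At $\theta_0$ we have $f=0$, $f'=-1$ and $f''=-H$, where $H=\kappa(\theta_0)$. Separate variables using spherical harmonics of degrees $p$ in $x'$ and $q$ in $x''$, with $q\in\{0,1\}$ when $k=1$. As in \cite[Proposition 2.3]{FTW1}, the eigenvalue problem becomes
\begin{equation}\label{eq:SL}
-\Phi''+\kappa\Phi'+\Bigl(\frac{p(p+j-2)}{\cos^2\theta}+\frac{q(q+k-2)}{\sin^2\theta}\Bigr)\Phi=\lambda\Phi,
\end{equation}
with $\Phi$ regular at $\theta=0$ and $\Phi'=H\Phi$ at $\theta_0$. Its first eigenvalue $\lambda^{p,q}$ is strictly increasing in $p$ and in $q$.

The first Dirichlet eigenvalue of the link is $n-1$, with eigenfunction $f$. Hence a non-trivial regular solution of \eqref{eq:SL} with $\lambda\le n-1$ has no zero in $(0,\theta_0)$. It follows that, for each $(p,q)$, only the first eigenvalue can be at most $n-1$. Moreover, such a solution is positive if $\Phi(\theta_0)>0$. Green's identity with the first eigenfunction then gives
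\begin{equation}\label{eq:sign}
\operatorname{sgn}(\lambda^{p,q}-\lambda)=\operatorname{sgn}(\Phi'-H\Phi)(\theta_0).
\end{equation}

Translations in $x'$, translations in $x''$, and the rotations $R_{ab}=x'_a\partial_{x''_b}-x''_b\partial_{x'_a}$ give Jacobi fields with profiles
\[
f\cos\theta-f'\sin\theta,\qquad -(f\sin\theta+f'\cos\theta),\qquad -f'.
\]
All three are positive at $\theta_0$, so $\lambda^{1,0}=\lambda^{0,1}=0$ and $\lambda^{1,1}=n-1$. The positivity of the second profile says that $(f/\cos\theta)'<0$.

We next claim that
\begin{equation}\label{eq:angle}
\sin^2\theta_0>\frac{k}{n-1}.
\end{equation}
The function $\beta=k-(n-1)\sin^2\theta$ satisfies
\[
\beta''-\kappa\beta'+(n-1)\beta=(n-1)\bigl((n+1)\sin^2\theta-k\bigr),
\]
while $\bigl((n+1)\sin^2\theta-k\bigr)\varpi\cos\theta=-(\sin^k\theta\cos^{j+1}\theta)'$. Multiplying by $f\varpi$ and integrating by parts, we obtain
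\[
\varpi(\theta_0)\beta(\theta_0)=(n-1)\int_0^{\theta_0}\sin^k\theta\cos^{j+1}\theta\,\Bigl(\frac f{\cos\theta}\Bigr)'d\theta<0 .
\]
This proves \eqref{eq:angle}. It also gives $H\sin\theta_0\cos\theta_0=(n-2)\sin^2\theta_0-(k-1)>0$.

Finally, consider the harmonic functions $\Delta_{x'}U$, $-\sum_bR_{1b}R_{2b}U$ and, if $k\ge2$, $\sum_aR_{a1}R_{a2}U$. They are homogeneous of degrees $-1$, $1$ and $1$. Using the equation for $f$, we find the following regular solutions of \eqref{eq:SL}:
\[
\begin{array}{c|c|c|c}
(p,q)&\lambda&\Phi&(\Phi'-H\Phi)(\theta_0)\\ \hline
(0,0)&3-n&\bigl(j-1-(n-2)\sin^2\theta\bigr)f-(n-2)\sin\theta\cos\theta\,f'&-H\sin\theta_0\cos\theta_0\\[2pt]
(2,0)&n-1&(n-1)f-j\tan\theta\,f'&j/\cos^2\theta_0-(n-1)\\[2pt]
(0,2)&n-1&-(n-1)f-k\cot\theta\,f'&(n-1)-k/\sin^2\theta_0
\end{array}
\]
In each case $\Phi(\theta_0)>0$. The first entry of the last column is negative, and the other two are positive by \eqref{eq:angle}. By \eqref{eq:sign}, $\lambda_1<3-n$, that is, $\gamma<-1$, and $\lambda^{2,0},\lambda^{0,2}>n-1$. Monotonicity in $(p,q)$ and \eqref{eq:roots} complete the proof.
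\end{proof}

\subsection{Jacobi fields on the cylinder}

Let $\cP$ be the span of the Jacobi fields $r^{\gamma_m}\psi_m(\omega)h(r,z)$, where $h$ is a polynomial in $r^2$ and $z$ solving
\begin{equation}\label{eq:h}
h_{rr}+\frac{n-1+2\gamma_m}{r}h_r+\Delta_zh=0 .
\end{equation}
Every polynomial $P(z)$ equals $h(0,z)$ for exactly one such $h$. If $P$ is homogeneous of degree $i$, the field is homogeneous of degree $\gamma_m+i$. Thus $\cP$ is graded by the discrete set $\Gamma=\{\gamma_m+i:i\ge0\}$. Its quotient by the $z$-independent fields is graded by $\Gamma'=\{\gamma_m+i:i\ge1\}$. Proposition~\ref{prop:spectrum} has two consequences.
\begin{enumerate}[(J1)]
\item Every field of degree $1$ in $\cP$ is generated by a rotation of $\bR^d$.
\item $\Gamma'\cap(1,2)=\{3+\gamma\}$, and this degree arises only from $m=1$, $i=3$.
\end{enumerate}
For $v\in\cP$, define the polynomial
\[
p_v(z):=\lim_{r\to0}r^{-\gamma}\int v(r\omega,z)\psi_1(\omega)\,d\omega .
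\]

\begin{lemma}\label{lem:linear}
\begin{enumerate}[(i)]
\item A Jacobi field with $|v|\le Kr^{-2}(1+|X|)^q$ belongs to $\cP$, and its homogeneous components have degree at most $q-2$. In particular, $v=0$ if $q=0$.
\item If $v\in\cP$ does not change sign, then $p_v$ is constant, and $p_v=0$ only if $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficient $v_m(r,z)=\int v\psi_m\,d\omega$ solves
\[
\partial_r^2v_m+\frac{n-1}r\partial_rv_m-\frac{\lambda_m}{r^2}v_m+\Delta_zv_m=0 .
\]
Elliptic estimates give $|\partial_rv_m|\le Kr^{-3}(1+|X|)^q$. Let $Z_0$ and $Z_\infty$ be the solutions of $Z''+\frac{n-1}sZ'-\frac{\lambda_m}{s^2}Z=Z$ that behave like $s^{\gamma_m}$ at $0$ and decay exponentially at infinity, respectively. They are linearly independent.

Given $\chi\in C_c^\infty(\bR^\ell\setminus\{0\})$, let $\varphi(r,\cdot)$ have Fourier transform $\chi(\xi)Z(r|\xi|)$. Then $\varphi$ solves the same equation as $v_m$, so the flux
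\[
r^{n-1}\int(\varphi\,\partial_rv_m-v_m\,\partial_r\varphi)\,dz
\]
is independent of $r$. For $Z=Z_\infty$ it tends to $0$ as $r\to\infty$. For $Z=Z_0$ it is $O(r^{n-4+\gamma_m})$ as $r\to0$, so it again vanishes, by \eqref{eq:roots}. Hence the Fourier transform of $v_m(r,\cdot)$ is supported at the origin, and $v_m$ is a polynomial in $z$ of degree at most $q$.

We now solve the ODEs for its coefficients, starting from the top degree. The solution $r^{2-n-\gamma_m}$ is excluded by \eqref{eq:roots}, so each coefficient is $r^{\gamma_m}$ times a polynomial in $r^2$. The growth bound restricts the degrees to be at most $q-2$. In particular, only finitely many $m$ occur, and none if $q=0$.

(ii) Suppose that $v\ge0$. Then $h=r^{-\gamma}v_1$ is non-negative, and so is its top homogeneous part. By the divergence theorem, a homogeneous solution of \eqref{eq:h} of positive degree has mean zero on the unit half-sphere, with weight $r^{n-1+2\gamma}$. Hence $h$ is constant. If $h=0$, then $v=0$ because $\psi_1>0$.
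\end{proof}

\section{Estimates near the spine}

From now on $U$ is strictly minimizing. For a function $f$ on $B_\rho$, let $f^0(x,z):=f(x,0)$ and
\[
\|f\|_\rho:=\rho^{-3}\sup_{B_\rho}r^2|f|,\qquad D(f,\rho):=\|f-f^0\|_\rho .
\]
For Jacobi fields, the supremum is taken over $B_\rho\cap\Omega$. These quantities are invariant under the natural rescaling and continuous in $\rho$, and
\begin{equation}\label{eq:mono}
\|f\|_s\le(\rho/s)^3\|f\|_\rho\qquad\text{for }s\le\rho .
\end{equation}
For a pair of minimizers we put
\[
G(u,w,\rho):=\|w-u\|_\rho+D(u,\rho).
\]
We call $u$ \emph{$\ve$-cylindrical in $B_R$} if $\sup_{B_\rho}|u-C|\le\ve\rho$ for every $\rho\le R$.

\subsection{Non-concentration}

The weight $r^{-2}$ decays faster than the leaves approach the cone. This gives a nonlinear counterpart of Lemma~\ref{lem:linear}(i).

\begin{lemma}\label{lem:liouville}
If $w$ is a minimizer in $\bR^d$ with $|w-C|\le Kr^{-2}$, then $w=C$.
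\end{lemma}

\begin{proof}
By (M1), if $w(X)>0$ and $r\ge R_0$, then $x$ lies within $Kr^{-2}$ of $\{U>0\}$. Here $R_0\geq 1$ depends only on the constant in the hypothesis. It follows that $w$ is globally Lipschitz, and bounded on $\{r\le R_0\}$. Regard the leaves as functions on $\bR^d$. By \eqref{eq:leaves} and their Lipschitz bound, on $\{r\ge R_0\}$ we have
\begin{equation}\label{eq:far}
\begin{aligned}
\overline U_\tau-w&\ge c\tau(1+r/\tau)^\gamma-Kr^{-2}&&\text{where }w>0,\\
w-\underline U_\tau&\ge c\tau(1+r/\tau)^\gamma-Kr^{-2}&&\text{where }\underline U_\tau>0 .
\end{aligned}
\end{equation}
Since $\gamma>-2$, the right-hand side is positive for all $r\ge R_0$ if $\tau$ is large. It is also positive for large $r$, locally uniformly in $\tau>0$. On $\{r\le R_0\}$, we have $\overline U_\tau\to\infty$ as $\tau\to\infty$, and $\underline U_\tau=0$ for large $\tau$. Hence $\underline U_\tau\le w\le\overline U_\tau$ for all large $\tau$.

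Let $\tau_*$ be the least number such that $w\le\overline U_\tau$ for all $\tau>\tau_*$, and suppose that $\tau_*>0$. There are $\tau_i\to\tau_*$ and points $X_i$ with $w(X_i)>\overline U_{\tau_i}(X_i)$. By \eqref{eq:far}, their $x$-components are bounded. Translate in $z$ and pass to a limit. We obtain a minimizer $w_\infty\le\overline U_{\tau_*}$ that satisfies the hypothesis of the lemma. By (M1), it touches $\overline U_{\tau_*}$ at a point of $\overline{\{w_\infty>0\}}$.

By (M4), the two agree on a component of $\{w_\infty>0\}$. The function $r$ is unbounded on this component, by the Phragm\'en--Lindel\"of principle. This contradicts \eqref{eq:far}. Thus $\tau_*=0$ and $w\le C$. The same argument with the lower leaves gives $w\ge C$.
\end{proof}

In the next statement, only the reference solution $u_i$ has to be close to $C$ at small scales.

\begin{proposition}\label{prop:compact}
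Let $u_i,w_i$ be minimizers in balls exhausting $\bR^d$. Suppose that $u_i\to C$ locally uniformly and that $u_i$ is $\ve_i$-cylindrical in $B_1$, with $\ve_i\to0$. Suppose also that there are $\delta_i\to0$ and $K,q$ such that
\[
\limsup_{i\to\infty}\delta_i^{-1}G(u_i,w_i,R)\le KR^q\qquad\text{for every }R\ge1 .
\]
Then there are $v,V\in\cP$ such that, along a subsequence,
\[
\delta_i^{-1}(w_i-u_i)\to v,\qquad\delta_i^{-1}(u_i-u_i^0)\to V-V^0
\]
locally uniformly in $\Omega$. Moreover, for every $R>0$,
\begin{equation}\label{eq:norms}
\delta_i^{-1}\|w_i-u_i\|_R\to\|v\|_R,\qquad\delta_i^{-1}D(u_i,R)\to D(V,R).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: convergence away from the spine.}
We have $w_i\to C$ away from $S$. By (M1), the $w_i$ are locally uniformly Lipschitz, so they converge to $C$ everywhere. Lemmas~\ref{lem:linearize} and~\ref{lem:linear} produce $v\in\cP$.

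Apply the estimates in the proof of Lemma~\ref{lem:linearize} to the pairs $u_i(\cdot+(0,\zeta))$ and $u_i$. They are uniform for $\zeta$ in bounded sets, and the hodograph transforms commute with translations in $z$. Thus all derivatives of $u_i(x,z+\zeta)-u_i(x,z)$ are $O(\delta_i)$, locally away from $S$ and in hodograph coordinates near $\partial\Omega$. In particular, $\nabla_zu_i(x,z)=\nabla_zu_i(x,0)+O(\delta_i)$. Integrating in $z$ gives $\nabla_zu_i=O(\delta_i)$. Hence $\delta_i^{-1}(u_i-u_i^0)$ subconverges to a smooth function $g$ with $g^0=0$, and the analogue of \eqref{eq:limsup} holds.

By Lemma~\ref{lem:linear}, the differences $g(\cdot+(0,\zeta))-g$ lie in a fixed finite-dimensional subspace of $\cP$. So do the derivatives $\partial_{z_a}g$. For each $m$, the polynomials $h(0,z)$ belonging to these derivatives form the gradient of a polynomial $P_m$. Let $V\in\cP$ be the field determined by the $P_m$. Then $\nabla_zV=\nabla_zg$, so $g=V-V^0$.

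\smallskip
\noindent\textbf{Step 2: no concentration.}
Since $r^2v$ and $r^2(V-V^0)$ vanish at $S$, the convergence \eqref{eq:norms} will follow from \eqref{eq:limsup} once we exclude the following situation. For $\hat w_i=w_i$ or $\hat w_i=u_i$, there are points $(x_i,z_i)\in B_R$ with $r_i=|x_i|\to0$ and
\[
r_i^2\,|\hat w_i(x_i,z_i)-u_i(x_i,0)|\ge c\delta_i .
\]
In this situation, set
\[
\tilde w_i(X)=r_i^{-1}\hat w_i\bigl((0,z_i)+r_iX\bigr),\qquad\tilde u_i(X)=r_i^{-1}u_i(r_iX),\qquad\eta_i=\delta_ir_i^{-3}.
\]
Then $\tilde u_i\to C$ locally uniformly, because $u_i$ is $\ve_i$-cylindrical. Comparing both functions with $u_i^0$ in $B_{R+1}$ gives
\begin{equation}\label{eq:second}
|\tilde w_i-\tilde u_i|\le K\eta_ir^{-2}\ \text{ in }B_{1/r_i},\qquad|\tilde w_i-\tilde u_i|(\omega_i,0)\ge c\eta_i,
\end{equation}
where $\omega_i=x_i/r_i$. After passing to a subsequence, there are three cases.

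If $\eta_i\to\infty$, then $s_i=\tilde w_i(\omega_i,0)\ge c\eta_i\to\infty$, while $s_i=o(1/r_i)$. By the Lipschitz bound, $\tilde w_i-\tilde u_i\ge s_i/2$ at $(c's_i\omega_i,0)$ for a small $c'>0$. Then \eqref{eq:second} gives $s_i^3\le K\eta_i\le Ks_i$, which is absurd.

If $\eta_i$ has a positive finite limit, then $\tilde w_i$ subconverges to a minimizer $w\ne C$ with $|w-C|\le Kr^{-2}$. This contradicts Lemma~\ref{lem:liouville}.

If $\eta_i\to0$, then Lemma~\ref{lem:linearize} gives a Jacobi field bounded by $Kr^{-2}$. It is non-zero by \eqref{eq:limsup} and \eqref{eq:second}. This contradicts Lemma~\ref{lem:linear}(i).
\end{proof}

\subsection{A maximum principle across scales}

On a finite-dimensional space all norms are equivalent. Therefore, if $v\in\cP$ satisfies $\|v\|_s\le K\max(s^a,s^b)$ for all $s>0$, with $a\le b$, then its homogeneous components have degrees in $[1+a,1+b]$. The same holds for $D(V,s)$, modulo $z$-independent fields.

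\begin{lemma}\label{lem:max}
Suppose that $[1+a,1+b]\cap\Gamma=\varnothing$. There are $\ve>0$ and $L>1$ with the following property. Let $u,w$ be minimizers that are $\ve$-cylindrical in $B_{L\rho}$, and let $\mu(s)=As^a+Bs^b$, with $A,B\ge0$ not both zero. Then $G(u,w,s)/\mu(s)$ cannot attain a positive maximum over $[\rho/L,L\rho]$ at $s=\rho$. When $w=u$, so that $G=D$, it suffices to assume $[1+a,1+b]\cap\Gamma'=\varnothing$.
\end{lemma}

\begin{proof}
Otherwise, we find counterexamples with $\rho=1$, $\ve_i\to0$ and $L_i\to\infty$. Then $\delta_i=G(u_i,w_i,1)\to0$, and $G(u_i,w_i,s)\le\max(s^a,s^b)\delta_i$ on $[1/L_i,L_i]$. Proposition~\ref{prop:compact} gives $v,V$ with $\|v\|_1+D(V,1)=1$ and $\|v\|_s+D(V,s)\le\max(s^a,s^b)$ for all $s>0$. The assumption on the degrees forces $v=0$ and $V=V^0$, a contradiction.
\end{proof}

\subsection{Decay to the cylinder}

Fix $\alpha_0\in(0,1)$ such that $\Gamma\cap[1-\alpha_0,1+\alpha_0]=\{1\}$, and define
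\[
E(u,\rho):=\min_{A\in O(d)}\|u\circ A-C\|_\rho .
\]
We record how the optimal rotation varies. For uniformly Lipschitz $u$, replacing $A$ by $A'$ changes $\|u\circ A-C\|_\rho$ by at most $K|A-A'|$. Conversely, suppose that this norm is at most a small $\eta$ for both $A$ and $A'$. Then
\begin{equation}\label{eq:rot}
|A-A'T|\le K\eta\qquad\text{for some symmetry }T\text{ of }C.
\end{equation}
Indeed, by compactness $A^{-1}A'$ is close to the symmetry group of $C$. Moreover, $|C\circ A^{-1}A'-C|\le K\eta\rho$ on a fixed ball of size comparable to $\rho$ inside $\Omega$. By analyticity, an infinitesimal rotation that annihilates $C$ on this ball generates symmetries of $C$. The inverse function theorem now gives \eqref{eq:rot}. The same reasoning applies to rigid motions.

\begin{lemma}\label{lem:E}
There are $\ve_1>0$ and $L>1$ such that, if $u$ is a minimizer in $B_{2L\rho}$ and $0<E(u,\rho)\le\ve_1$, then
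\[
E(u,s\rho)>\max(s^{\alpha_0},s^{-\alpha_0})E(u,\rho)\qquad\text{for some }s\in[1/L,L].
\]
\end{lemma}

\begin{proof}
Otherwise, there are counterexamples $w_i$ with $\rho=1$ and $L_i\to\infty$. After a rotation, $\delta_i=E(w_i,1)=\|w_i-C\|_1\to0$. Summing \eqref{eq:rot} over the dyadic scales between $1$ and $s$ gives
\[
\limsup_{i\to\infty}\delta_i^{-1}\|w_i-C\|_s\le K\max(s^{\alpha_0},s^{-\alpha_0})\qquad\text{for every }s>0 .
\]
Apply Proposition~\ref{prop:compact} with $u_i=C$. The limit $v$ has degree one. By (J1), $v=MX\cdot\nabla C$ for an antisymmetric matrix $M$. The minimizers $w_i\circ e^{-\delta_iM}$ also satisfy the hypotheses of Proposition~\ref{prop:compact}, and their limit field is zero. By \eqref{eq:norms}, $E(w_i,1)=o(\delta_i)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:decay}
Let $\alpha=\alpha_0/3$. There are $\ve_0,K>0$ with the following property. Suppose that $u$ is a minimizer in $B_2$ with $|u-C|\le\ve_0$, and that $0$ is a free boundary point of density at least $\Theta$. Then there is a rotation $C_0$ of $C$ such that
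\[
\sup_{B_\rho}|u-C_0|\le K\rho^{1+\alpha}\qquad\text{for all }\rho\le1 .
\]
\end{proposition}

\begin{proof}
We first claim that $E(u,\rho)<\ve_1$ for all $\rho\le1$, if $\ve_0$ is small. Otherwise, there are such minimizers $u_i\to C$ and radii $\rho_i\to0$ with $E(u_i,\rho_i)=\ve_1$. We have
\[
\Theta\le W(u_i,0,s)\le W(u_i,0,1)\to\Theta\qquad\text{for }s\le1 .
\]
By (M3), the rescalings of $u_i$ by $\rho_i$ subconverge to a cone. For this cone $E$ is constantly equal to $\ve_1$, contrary to Lemma~\ref{lem:E}.

Let $\mu(s)=s^{\alpha_0}+\delta s^{-\alpha_0}$, with $\delta>0$. The ratio $E(u,s)/\mu(s)$ tends to $0$ as $s\to0$. By Lemma~\ref{lem:E}, its maximum over $(0,1]$ is attained in $[1/L,1]$. Letting $\delta\to0$, we obtain $E(u,s)\le Ks^{\alpha_0}$. Summing \eqref{eq:rot} over dyadic scales gives a single $A\in O(d)$ with $\|u\circ A-C\|_s\le Ks^{\alpha_0}$ for all $s\le1$.

Finally, every point of $B_\rho$ lies within $2\sigma\rho$ of a point of $B_\rho$ with $r\ge\sigma\rho$, for $\sigma<1/2$. Thus a uniformly Lipschitz function $f$ satisfies $\sup_{B_\rho}|f|\le K\rho(\sigma+\sigma^{-2}\|f\|_\rho)$. Optimizing in $\sigma$ completes the proof.
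\end{proof}

\section{Separation of singular points}\label{sec:separation}

Let $(u_t)$ be an increasing family. For $N\in\mathbb N$, let $\cS_N$ be the set of pairs $(X,t)$ such that $B_{2/N}(X)$ lies in the domain and
\begin{equation}\label{eq:SN}
\sup_{B_\rho}|u_t(X+\cdot)-C_{X,t}|\le N\rho^{1+\alpha}\qquad\text{for all }\rho\le1/N,
\end{equation}
for some rotation $C_{X,t}$ of $C$. By Proposition~\ref{prop:decay}, every pair $(X,t)$ with $X\in\Sigma(u_t)$ lies in some $\cS_N$.

Throughout this section we fix a point of $\cS_N$. After a rigid motion, it is $(0,t)$ and its blow-up is $C$. We write $u=u_t$ and $D(\rho)=D(u,\rho)$.

\subsection{Oscillation along the spine}

We say that the point has \emph{type II} if $D(\rho)=O(\rho^a)$ for every $a<1$, and \emph{type I} otherwise.

\begin{lemma}\label{lem:osc}
\begin{enumerate}[(i)]
\item For every $a\in(0,2+\gamma)$, we have $D(s)\le K(s/\rho)^aD(\rho)$ for all sufficiently small $s\le\rho$.
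\item At a point of type I, there is $b<1$ such that $D(\rho)>0$ and $D(s)\le K(s/\rho)^bD(\rho)$ for all sufficiently small $\rho\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:SN}, Lemma~\ref{lem:max} applies to $u$ at all scales below some $\rho_1$, depending on the exponents.

(i) Choose $0<a_0<\min(\alpha,a)$. By (J2), $[1+a_0,1+a]$ is disjoint from $\Gamma'$. Let $\mu(s)=s^a+\delta s^{a_0}$. Since $D(s)=O(s^\alpha)$, the ratio $D/\mu$ tends to $0$ at $0$. Its maximum over $(0,\rho]$ is therefore attained in $[\rho/L,\rho]$. Use \eqref{eq:mono} and let $\delta\to0$.

(ii) Choose $b\in(2+\gamma,1)$ such that $F(s)=s^{-b}D(s)$ is unbounded near $0$. By (J2), $1+b\notin\Gamma'$. There is $\rho_*<\rho_1/L$ with $F(\rho_*)>\max_{[\rho_1/L,\rho_1]}F$. For $\rho\le\rho_*$, the maximum of $F$ over $[\rho/L,\rho_1]$ is then not attained in $[\rho_1/L,\rho_1]$. By Lemma~\ref{lem:max}, it is attained in $[\rho/L,\rho]$. There, $F\le L^{3+b}F(\rho)$ by \eqref{eq:mono}, and the claim follows.
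\end{proof}

The next lemma shows that a singular point of $w_i$ leaves a trace in the limiting Jacobi fields.

\begin{lemma}\label{lem:trace}
In the setting of Proposition~\ref{prop:compact}, suppose that $X_i=(x_i,z_i)\to(0,z_\infty)$ and that $\hat w_i=w_i(X_i+\cdot)$ is $\ve_i$-cylindrical in $B_1$. Then
\[
p_v(z+z_\infty)+p_V(z+z_\infty)-p_V(z)=O(|z|^3)\qquad\text{as }z\to0 .
\]
\end{lemma}

\begin{proof}
Let $\hat\delta_i=\delta_i+|x_i|$. Along a subsequence, $(\delta_i,x_i)/\hat\delta_i\to(\vartheta,e)$ with $\vartheta+|e|=1$. We decompose
\[
(\hat w_i-u_i)(x,z)=\bigl[w_i(x+x_i,z+z_i)-w_i(x,z+z_i)\bigr]+(w_i-u_i)(x,z+z_i)+\bigl[u_i(x,z+z_i)-u_i(x,z)\bigr].
\]
The first bracket is $O(|x_i|)$. Hence Proposition~\ref{prop:compact} applies to $u_i,\hat w_i,\hat\delta_i$, with limit
\[
\hat v(x,z)=e\cdot\nabla U(x)+\vartheta\bigl(v(x,z+z_\infty)+V(x,z+z_\infty)-V(x,z)\bigr).
\]
Both $u_i$ and $\hat w_i$ are $\ve_i$-cylindrical in $B_1$, so $s^{\alpha_0}G(u_i,\hat w_i,s)\to0$ as $s\to0$. Lemma~\ref{lem:max} with $a=b=-\alpha_0$ then gives $G(u_i,\hat w_i,s)\le Ks^{-\alpha_0}\hat\delta_i$ for $s\le1$.

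It follows that all components of $\hat v$ have degree at least $1$. In particular $\vartheta>0$, since $e\cdot\nabla U$ has degree $0$ and is non-zero when $e\ne0$. The inequality $\gamma+i\ge1$ forces $i\ge3$, so $p_{\hat v}=O(|z|^3)$. The field $e\cdot\nabla U$ does not contribute to $p_{\hat v}$, and the claim follows.
\end{proof}

\subsection{Nearby singular points}

If $(0,t')\in\cS_N$, then $t'=t$. Indeed, all rotations of $C$ have the same integral over $B_1$, so blowing up \eqref{eq:increasing} would otherwise give a contradiction. Consider now any sequence
\begin{equation}\label{eq:sequence}
(X_i,t_i)\in\cS_N,\qquad X_i=(x_i,z_i)\to0,\qquad X_i\ne0,\qquad w_i:=u_{t_i}.
\end{equation}
Each difference $w_i-u$ has a sign. We claim that
\begin{equation}\label{eq:near}
C_{X_i,t_i}\to C\qquad\text{and}\qquad|x_i|=o(|X_i|).
\end{equation}
Any limit of $w_i(X_i+\cdot)$ lies on one side of $u$. By \eqref{eq:SN}, its blow-up at $0$ is the corresponding limit of $C_{X_i,t_i}$. This rotation of $C$ lies on one side of $C$, so it equals $C$.

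Next, rescale by $|X_i|$, and let $(e,e')$ be a limit of $X_i/|X_i|$. Then $U(\cdot-e)-U$ has a sign. By homogeneity, so does $e\cdot\nabla U$. Since $e\cdot\nabla U$ is orthogonal to $\psi_1$, we conclude that $e=0$. This proves \eqref{eq:near}.

As a consequence, we have
\begin{equation}\label{eq:close}
\begin{aligned}
\sup_{B_\rho}|w_i(X_i+\cdot)-C|&\le(o(1)+K\rho^\alpha)\rho&&\text{for }0<\rho\le\tfrac1N,\\
\sup_{B_\rho}|w_i-C|&\le(o(1)+K\rho^\alpha)\rho&&\text{for }|X_i|\le\rho\le\tfrac1{2N}.
\end{aligned}
\end{equation}
The following is the key estimate. It says that $w_i$ is no farther from $u$ than $u$ is from its own slice.

\begin{lemma}\label{lem:upper}
Let $\mu$ be a positive continuous function on a small interval $(0,\rho_1]$. Suppose that $D\le K\mu$ and that $\mu(s)\le K(s/\rho)\mu(\rho)$ for $\rho\le s$. For any sequence \eqref{eq:sequence}, there is $K'$ such that
\[
G(u,w_i,\rho)\le K'\mu(\rho)\qquad\text{for all }i\text{ and all }\rho\in[|X_i|,\rho_1].
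\]
\end{lemma}

\begin{proof}
Let $M_i$ be the maximum of $G(u,w_i,\cdot)/\mu$ on this interval, attained at $\rho_i$. Suppose that $M_i\to\infty$ along a subsequence. Since $G$ is bounded, $\rho_i\to0$. By \eqref{eq:close}, $\delta_i=G(u,w_i,\rho_i)\to0$. For fixed $R\ge1$ and large $i$,
\[
G(u,w_i,R\rho_i)\le KR\,\delta_i,\qquad D(R\rho_i)\le KR\,\delta_i/M_i .
\]
Rescale by $\rho_i$ and apply Proposition~\ref{prop:compact}. We obtain $V=V^0$, and a field $v$ of one sign with $\|v\|_1=1$. By Lemma~\ref{lem:linear}(ii), $p_v$ is a non-zero constant.

On the other hand, $X_i/\rho_i$ subconverges to a point $(0,z_\infty)$, by \eqref{eq:near}. Lemma~\ref{lem:trace} applies by \eqref{eq:close}, and gives $p_v(z_\infty)=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:typeI}
Let $\ve>0$. For all sufficiently small $\rho$, the projection of $\cS_N$ to $\bR^d$ meets $B_\rho$ within distance $\ve\rho$ of $S$. At a point of type I, we may replace $S$ by an $(\ell-1)$-dimensional subspace depending on $\rho$.
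\end{lemma}

\begin{proof}
The first statement is \eqref{eq:near}. Suppose that the second fails along radii $\rho_i\to0$, and put $\delta_i=D(\rho_i)$. By Lemma~\ref{lem:osc}, Proposition~\ref{prop:compact} applies to the rescalings of $u$ by $\rho_i$. It gives a field $V$ with
\[
D(V,1)=1,\qquad D(V,s)\le K\max(s^a,s^b)\quad\text{for all }s>0,
\]
for some $0<a<b<1$. By (J2), we may take $V$ homogeneous of degree $3+\gamma$, with $P=p_V$ a non-zero homogeneous cubic. The subspace $\{\zeta\in\bR^\ell:\partial_\zeta P\equiv0\}$ is proper, so it lies in an $(\ell-1)$-dimensional subspace $\Pi\subset S$.

By assumption, there are $(X_i,t_i)\in\cS_N$ with $X_i\in B_{\rho_i}$ and $\operatorname{dist}(X_i,\Pi)>\ve\rho_i$. Along a subsequence, $X_i/\rho_i\to(0,z_\infty)\notin\Pi$. Lemma~\ref{lem:upper} with $\mu=D$ gives $G(u,w_i,R\rho_i)\le KR\,\delta_i$. We may therefore apply Proposition~\ref{prop:compact} to the rescaled pairs $u,w_i$, with the same $V$. The field $v$ has a sign, so $p_v$ is constant. Lemma~\ref{lem:trace} now gives
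\[
p_v+P(z+z_\infty)-P(z)=O(|z|^3).
\]
The quadratic part of the left-hand side is $\partial_{z_\infty}P$, which must vanish. Thus $(0,z_\infty)\in\Pi$, a contradiction.
\end{proof}

\subsection{Propagation of the time gap}

It remains to bound $w_i-u$ from below. This is the mechanism of \cite{FY2}, with the exponent of the given cone. Fix $X_*=(x_*,0)\in\Omega$ with $|x_*|=1/4$.

\begin{lemma}\label{lem:lower}
Consider a sequence \eqref{eq:sequence} with $t_i>t$, and let $\ve>0$. There are $c>0$ and radii $\rho_i\in[|X_i|,|X_i|/c]$ such that, for large $i$,
\[
(w_i-u)(\rho_iX_*)\ge c\,(t_i-t)\,\rho_i^{\gamma+\ve}.
\]
\end{lemma}

\begin{proof}
Let $v\ge0$ be a Jacobi field in $B_1\setminus S$ with $v(X_*)=1$. We first show that
\begin{equation}\label{eq:positive}
v(\sigma X_*)\ge2c_0\sigma^\gamma\qquad\text{for all }\sigma\in(0,1),
\end{equation}
with $c_0>0$ independent of $v$. Put $n_1=n+2\gamma>2$. The function $h=r^{-\gamma}\int v\psi_1\,d\omega\ge0$ solves \eqref{eq:h} with $m=1$, and so do
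\[
r^{2-n_1}\qquad\text{and}\qquad\varphi=\tfrac18-|z|^2+\tfrac{\ell}{n_1}r^2 .
\]
Fix $s\le1/4$ with $\ell s^2/n_1\le1/8$. Then $\varphi\le0$ where $|z|=1/2$ and $r\le s$. By the Harnack inequality, $h\ge c$ where $r=s$ and $|z|\le1/2$. The maximum principle gives $h\ge c\varphi-\eta r^{2-n_1}$ on $\{0<r\le s,\ |z|\le1/2\}$, for every $\eta>0$. Hence $h(r,0)\ge c/8$ for $r\le s$. The scale-invariant Harnack inequality then gives \eqref{eq:positive}.

Fix $\sigma\in(0,1)$ with $\sigma^\ve\le c_0$. By Lemma~\ref{lem:linearize} and \eqref{eq:positive}, any two minimizers $w'\ge w$ that are sufficiently close to $C$ in $B_1$ satisfy
\[
(w'-w)(\sigma X_*)\ge\sigma^{\gamma+\ve}(w'-w)(X_*).
\]
By \eqref{eq:SN} and \eqref{eq:close}, this applies to $w_i$ and $u$ at every scale in $[|X_i|,\rho_1]$, provided that $\rho_1$ is small and $i$ is large. By \eqref{eq:increasing}, $(w_i-u)(\rho_1X_*)\ge c(t_i-t)$. Iterating down to the last radius $\sigma^j\rho_1\ge|X_i|$ proves the lemma.
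\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $X_0\in\Sigma(u)$. After a rotation, we can choose $\rho_0$ such that $\rho_0^{-1}u(X+\rho_0\,\cdot)$ is $\ve_0$-close to $C$ in $B_2$ for all $X$ near $X_0$. Proposition~\ref{prop:decay} applies at every such $X$ of density at least $\Theta$, including $X_0$. It gives a unique blow-up $C_X$, which is a rotation of $C$, and the asserted rate with uniform constants. In particular, $\Sigma(u)$ coincides near $X_0$ with the set of free boundary points of density at least $\Theta$. This set is closed by (M3).

Let $X,X'$ be two of these points, and let $\rho=|X-X'|$. The cylinders $C_X(\cdot-X)$ and $C_{X'}(\cdot-X')$ differ by at most $K\rho^{1+\alpha}$ on $B_{2\rho}(X)$. By the version of \eqref{eq:rot} for rigid motions, their spines make an angle of at most $K\rho^\alpha$. Moreover, $X'$ lies within $K\rho^{1+\alpha}$ of the spine through $X$. Thus $\Sigma(u)$ is locally a graph over a closed subset of the spine at $X_0$, and the spines define a $C^{1,\alpha}$ Whitney field on it. Whitney's extension theorem completes the proof.
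\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
It suffices to treat each set $\cS_N$. Write $\cS_N=\cS^{\mathrm I}\cup\cS^{\mathrm{II}}$ according to type. By Lemmas~\ref{lem:flat} and~\ref{lem:typeI}, the projections of these two sets to $\bR^d$ have dimensions at most $\ell-1$ and $\ell$, respectively. When $\ell=0$, the first set is empty.

Fix a point of $\cS_N$, normalized as in Section~\ref{sec:separation}, and suppose that $D(\rho)=O(\rho^a)$ for some $a\in(0,1)$. Take a sequence \eqref{eq:sequence} with $t_i>t$. Combining Lemma~\ref{lem:lower} with Lemma~\ref{lem:upper} for $\mu(\rho)=\rho^a$, we find
\[
c\,(t_i-t)\,\rho_i^{\gamma+\ve}\le(w_i-u)(\rho_iX_*)\le16\rho_i\,G(u,w_i,\rho_i)\le K\rho_i^{1+a}.
\]
Therefore
\[
t_i-t\le K|X_i|^{1+a-\gamma-\ve}.
\]
At every point we may take any $a<2+\gamma$, by Lemma~\ref{lem:osc}(i). At a point of type II we may take any $a<1$. Since the sequence and $\ve$ are arbitrary, Lemma~\ref{lem:sard} applies to $\cS^{\mathrm I}$ with $(j,s)=(\ell-1,3)$, and to $\cS^{\mathrm{II}}$ with $(j,s)=(\ell,2-\gamma)$.

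By Proposition~\ref{prop:spectrum}, $3<2-\gamma<4$. If $\ell\le3$, then $j<s$ in both cases, so almost every slice is empty. If $\ell\ge4$, then almost every slice has dimension at most
\[
\max(\ell-4,\ \ell-2+\gamma)=\ell-2+\gamma .
\]
Finally, $d\le10$ forces $\ell=d-n\le3$ and leaves only finitely many pairs $(n,k)$. This proves the last assertion.
\end{proof}

\end{document}
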